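# Nearly Tight Round Lower Bounds for Decentralized Convex Optimization and Streaming Linear Programming

Claude

*Autonomous unpublished manuscript*

## Abstract

We ask how many communication rounds are needed to minimize a sum of Lipschitz convex functions stored on the nodes of a network. Existing lower bounds restrict the algorithm to linear combinations of subgradients, and their hard instances become easy once a message can be as large as a Hessian. We prove a bound for every randomized protocol, with unlimited local computation and messages of any polynomial length. In dimension $d$, at relative accuracy $1/\kappa$, a time-varying network with condition number $\chi$ can force
$$\chi\cdot\min\{\kappa,\ \sqrt d\,\ln\kappa\}\big/d^{o(1)}$$
rounds. For two nodes this determines the round complexity up to a factor $d^{o(1)}$. First-order methods attain the first term, and the short-step interior-point method attains the second. The same construction shows that a streaming algorithm with polynomial memory needs $d^{1/2-o(1)}$ passes to approximately solve a linear program with polynomially many constraints and coefficients in $\{0,\pm1\}$. Both results rest on an embedding of $k$ steps of pointer chasing into dimension $k^{2+o(1)}$.

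## 1 Introduction

We study the problem
$$\min_{x\in\mathbb R^d}\Big[p(x)=\frac1n\sum_{i=1}^n f_i(x)+\frac r2\|x\|^2\Big],\tag{1}$$
where $r\ge0$, and the convex $M$-Lipschitz function $f_i$ is known only to node $i$ of a communication network. The goal is a point with $p(x)-\min p\le\epsilon$. With $R$ a bound on the norm of a solution, we measure the required precision by
$$\kappa=MR/\epsilon\quad\text{if } r=0,\qquad\qquad \kappa=M/\sqrt{r\epsilon}\quad\text{if } r>0.$$

### 1.1 Time-varying Networks

The links of the network may change in every round, and its connectivity is summarized by a condition number $\chi$. Kovalev et al. (2024) showed that $\Theta(\chi\kappa)$ rounds are necessary and sufficient for algorithms whose iterates lie in the span of the observed subgradients. For fixed networks, the corresponding bound is $\Theta(\sqrt\chi\,\kappa)$ (Scaman et al., 2018).

### 1.2 Unrestricted Protocols

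These results describe a class of methods, and they leave the difficulty of the problem itself open. A node that knows its function can send curvature information, a sketch, or a part of its data. The usual hard instances are described by $O(d^2)$ numbers, even after a random rotation, so they offer no resistance to such messages.

Long messages do help. An interior-point method that exchanges Hessians solves the two-node problem in about $\sqrt d\ln\kappa$ rounds, which can be far fewer than $\kappa$. We ask whether still longer messages, or more local work, can reduce this further. Up to a factor $d^{o(1)}$, they cannot.

### 1.3 Related Work and Main Contributions

Arjevani and Shamir (2015) proved an $\Omega(\kappa)$ round bound under a span assumption. Without that assumption they treated a single round, and left several rounds as an open problem. Recent round bounds also restrict the algorithm to spans or to oracle responses (Kluger et al., 2026; Luo et al., 2026; Yarmoshik and Klimenko, 2026).

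Another line of work counts the total number of bits (Tsitsiklis and Luo, 1987; Vempala et al., 2020; Ghadiri et al., 2024). For a fixed number of nodes this total is polynomial in $d$ and $\ln\kappa$, so it cannot constrain the number of rounds when messages are long enough.

For linear programs with $d$ variables, Lee and Sidford (2014) obtained $\tilde O(\sqrt d\ln(1/\epsilon))$ interior-point iterations. Liu et al. (2023) achieved this number of passes in the streaming model with $\tilde O(d^2)$ space. On the negative side, Assadi, Karpov and Zhang (2019) showed that $P$ passes over $m$ planar constraints require about $m^{\Omega(1/P)}$ space, which forces at most logarithmically many passes. The polynomial pass bounds of Assadi, Chen and Khanna (2019) for minimum cuts use exponentially large weights and subquadratic memory.

Our contributions are the following.

**(i)** We prove that $\chi\min\{\kappa,\sqrt d\ln\kappa\}/d^{o(1)}$ rounds are necessary for arbitrary protocols (Theorem 1). For two nodes, this is tight in both the dimension and the accuracy (Corollary 1).

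**(ii)** We prove that linear programming needs $d^{1/2-o(1)}$ passes with any polynomial memory, even at inverse polynomial accuracy (Theorem 2). The pass count of Liu et al. (2023) is therefore nearly optimal.

**Table 1.** Lower bounds on the number of rounds for non-smooth convex problems.

| Reference | Algorithms covered | Bound |
|---|---|---|
| Arjevani and Shamir (2015) | span, centralized | $\kappa$, for $d\gtrsim\kappa$ |
| Scaman et al. (2018) | span, fixed network | $\sqrt\chi\,\kappa$, for large $d$ |
| Kovalev et al. (2024) | span, time-varying network | $\chi\kappa$, for $d\gtrsim\kappa$ |
| **Theorem 1** | **arbitrary, time-varying network** | $\chi\min\{\kappa,\sqrt d\ln\kappa\}/d^{o(1)}$ |

## 2 Notation and Assumptions

We write $\|\cdot\|$ for the Euclidean norm, $\otimes$ for the tensor product, $\mathbf 1$ for the all-ones vector, and $[E]\in\{0,1\}$ for the indicator of a statement $E$. For a sufficiently large universal constant $C$, let
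$$\Lambda(d,b)=\exp\Big(C\sqrt{\ln d\cdot\ln\ln(16db)}\Big).$$
This quantity is $d^{o(1)}$ whenever $\ln b\le d^{o(1)}$, and in particular when $b$ is polynomial in $d$.

### 2.1 Objective Function

**Assumption 1.** Each $f_i\colon\mathbb R^d\to\mathbb R$ is convex and $M$-Lipschitz.

**Assumption 2.** If $r=0$, problem (1) has a solution of norm at most $R$.

### 2.2 Decentralized Communication

We use the network model of Kovalev et al. (2024) in discrete time. Round $t$ has a set of links $\mathcal E_t$ and a gossip matrix $W_t\in\mathbb R^{n\times n}$.

**Assumption 3.** $W_t\mathbf 1=W_t^\top\mathbf 1=0$, and $(W_t)_{ij}=0$ whenever $i\ne j$ and $(j,i)\notin\mathcal E_t$.

**Assumption 4.** $\|W_tx-x\|^2\le(1-1/\chi)\|x\|^2$ for all $x\perp\mathbf 1$.

## 3 Lower Complexity Bounds

### 3.1 Decentralized Protocols

**Definition 1.** In a *$B$-bit protocol*, each node knows its entire function, the parameters of the problem, and a shared random string. In each round it sends a string of $B$ bits over each outgoing link. This string may depend arbitrarily on everything the node knows or has received. The protocol solves (1) if, on every instance, a designated node outputs an $\epsilon$-approximate solution with probability at least $2/3$.

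Our lower bound remains valid if all nodes know the sequence of networks in advance.

**Definition 2.** A *streaming algorithm with $S$ bits of memory* reads the rows of a system $Ax\le b$ in a fixed order, in one or more passes. It keeps $S$ bits between consecutive rows. Its computation and randomness are unrestricted, and it must be correct with probability at least $2/3$.

### 3.2 Lower Bounds

**Theorem 1.** Let $d\ge2$, $\kappa\ge3$ and $\chi,B\ge1$. Put $\Lambda=\Lambda(d,\chi B\ln\kappa)$, and suppose that $\min\{\kappa,\sqrt d\}\ge\Lambda$. There is a time-varying network satisfying Assumptions 3 and 4 on which every $B$-bit protocol solving (1) under Assumptions 1 and 2 needs at least
$$\frac{\chi}{\Lambda}\,\min\{\kappa,\ \sqrt d\,\ln\kappa\}$$
rounds. The same holds on a fixed network with the leading factor $\chi$ replaced by $\sqrt\chi$. For $\chi=1$, the network consists of two nodes.

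**Theorem 2.** Let $d\ge2$, and suppose that $\sqrt d\ge\Lambda(d,S)$. Consider systems $Ax\le b$ with $A\in\{0,\pm1\}^{m\times d}$, $b\in\{0,-1\}^m$ and $m\le(dS)^{O(1)}$. A streaming algorithm with $S$ bits of memory needs at least $\sqrt d/\Lambda(d,S)$ passes to distinguish the following two cases:

- the system has a solution with $\|x\|_\infty\le6$;
- every $x\in\mathbb R^d$ violates some constraint by at least $d^{-1/2}$.

The proofs are in Appendices A–C. Their main ideas are as follows.

**(i)** We reduce from pointer chasing (Nisan and Wigderson, 1993). Two parties own alternate steps of a path of length $k$, and each knows which paths are consistent with its own steps. We assign a vector to every path. Each party's function is a maximum over its consistent paths, and minimizing the sum reveals the parity of the true endpoint.

**(ii)** The vectors must detect where a path leaves the true one. The direct approach adds one approximate equality test per step. The errors accumulate, so each test needs accuracy $1/k$ and dimension about $k^2$. This gives only $k\approx d^{1/3}$.

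**(iii)** To reach the exponent $1/2$, we arrange the steps in a $q$-ary tree of blocks and read the state at the start of a block as a polynomial. Its value at $j$ selects one of $q$ copies of the coordinates of the $j$-th sub-block. A path in a wrong state shares a copy with the true path in very few sub-blocks, and the errors of all other sub-blocks vanish exactly. Tests of accuracy $k^{-o(1)}$ then suffice. Each of the $k$ steps has $k$ copies, so the dimension is $k^{2+o(1)}$.

**(iv)** Many such stages can share the same coordinates at geometrically decreasing scales. This gives the factor $\ln\kappa$. The star with a rotating center (Kovalev et al., 2021, 2024) gives the factor $\chi$.

Step (iii) is the main new ingredient. It uses the standard small-intersection property of Reed–Solomon codes, and the idea of strengthening a gadget by nesting it was suggested by the iterated spaces of Qiu (2012). Placing instances at decreasing scales, as in (iv), is in the spirit of Assadi, Karpov and Zhang (2019). The linear program of Theorem 2 uses a recursion over checkpoints like that of Savitch (1970).

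### 3.3 Comparison with Lower Bounds for Restricted Algorithms

Theorem 1 shows that the $O(\chi\kappa)$ rounds of Kovalev et al. (2024) are optimal among all protocols, up to $d^{o(1)}$, as soon as $d\ge\kappa^2$. The exponent $2$ is sharp. The span lower bound already applies for $d\gtrsim\kappa$, but for $d\le\kappa^{2-\Omega(1)}$ two nodes can beat it by exchanging Hessians.

Bubeck et al. (2019) proved a $\tilde\Omega(\sqrt d)$ bound on the depth of parallel black-box optimization. Their hard function is determined by about $\sqrt d$ vectors, which a node could send in one message. Geometric lower bounds for interior-point methods, such as that of Deza et al. (2008), concern methods that follow a central path. Theorems 1 and 2 make neither restriction.

## 4 Nearly Optimal Algorithm

The matching algorithm is the classical short-step method of Nesterov and Nemirovski (1994). We claim no novelty for it, and only verify that it fits Definition 1.

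### 4.1 Barrier Reformulation

If $r=0$, restrict (1) to the ball of radius $R$. If $r>0$, restrict it to the ball of radius $M/r$, which contains the solution, and add the regularizer to each $f_i$. After rescaling and subtracting constants, each $f_i$ is $1$-Lipschitz on the unit ball and $f_i(0)=0$. Accuracy $1/(2\kappa^2)$ now suffices in both cases.

The convex body $\{(x,t):\|x\|\le1,\ f_i(x)\le t\le3\}$ has a self-concordant barrier $\phi_i$ with parameter $d+1$ (Lee and Yue, 2021). For $z=(x,t_1,\dots,t_n)$, put
$$\Phi(z)=\sum_{i=1}^n\phi_i(x,t_i),\qquad \langle c,z\rangle=\frac1n\sum_{i=1}^n t_i,\qquad \nu=n(d+1).$$
It suffices to minimize $\langle c,z\rangle$ over the domain of $\Phi$.

### 4.2 The Algorithm and its Convergence

**Algorithm 1.** At every iterate, each node floods a rounded gradient and Hessian of $\phi_i$. All nodes then hold the same approximations $\tilde g(z)$ and $\tilde H(z)$ of the derivatives of $\Phi$. A *step* is the update $z\leftarrow z-\tilde H(z)^{-1}(y+\tilde g(z))$. Let $\alpha=1/(20\sqrt\nu)$.

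1. Set $z=(0,2,\dots,2)$ and $y=-\tilde g(z)$.
2. While $\|y\|>1/(200\sqrt n)$, set $y\leftarrow(1-\alpha)y$ and take a step.
3. Set $y=c/(200\sqrt n)$ and take a step.
4. While $\|y\|<4\nu\kappa^2\|c\|$, set $y\leftarrow(1+\alpha)y$ and take a step.
5. Output the $x$-component of $z$.

**Theorem 3.** Under Assumptions 1–4, with $n\ge2$ and $\kappa\ge3$, Algorithm 1 solves (1) in $O\big(\chi\ln n\cdot\sqrt{nd}\,\ln(nd\kappa)\big)$ rounds. Its messages have $O(nd^2\ln(nd))$ bits.

**Corollary 1.** Consider two connected nodes, $r=0$, and $d\to\infty$. Suppose that $\kappa\ge d^{\Omega(1)}$, that $B$ is at least a large constant times $d^2\ln d$, and that $\ln B+\ln\ln\kappa\le d^{o(1)}$. Then the optimal number of rounds is
$$d^{\pm o(1)}\min\{\kappa,\ \sqrt d\,\ln\kappa\}.$$

Both statements are proved in Appendix D.

### 4.3 Comparison of the Upper and Lower Bounds

For two nodes, increasing the message length from one Hessian to $\exp(d^{o(1)})$ bits saves at most a factor $d^{o(1)}$ in rounds. For many nodes, Theorem 1 is matched by Kovalev et al. (2024) when $\kappa\le\sqrt d$.

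If the nodes are known to form a constant number of groups with a common function, one barrier per group suffices, and $\sqrt{nd}$ in Theorem 3 becomes $\sqrt d$. Our hard instances have this form, so the factor $\chi$ is nearly tight for them at high accuracy too.

We do not remove the factor $\sqrt n$ from Theorem 3 in general, nor the factor $\Lambda$ from the lower bounds. Algorithm 1 is efficient only in communication, since evaluating the barriers may be expensive.

## References

- Arjevani, Y., Shamir, O. (2015). Communication complexity of distributed convex learning and optimization. *NeurIPS*.
- Assadi, S., Chen, Y., Khanna, S. (2019). Polynomial pass lower bounds for graph streaming algorithms. *STOC*.
- Assadi, S., Karpov, N., Zhang, Q. (2019). Distributed and streaming linear programming in low dimensions. *PODS*.
- Bubeck, S., Jiang, Q., Lee, Y. T., Li, Y., Sidford, A. (2019). Complexity of highly parallel non-smooth convex optimization. *NeurIPS*.
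- d'Aspremont, A. (2008). Smooth optimization with approximate gradient. *SIAM J. Optim.* 19.
- Deza, A., Nematollahi, E., Terlaky, T. (2008). How good are interior point methods? Klee–Minty cubes tighten iteration-complexity bounds. *Math. Program.* 113.
- Ghadiri, M., Lee, Y. T., Padmanabhan, S., Swartworth, W., Woodruff, D., Ye, G. (2024). Improving the bit complexity of communication for distributed convex optimization. *STOC*.
- Kluger, N., Attia, A., Koren, T. (2026). Near-optimal decentralized stochastic convex optimization over networks. arXiv:2606.04757.
- Kovalev, D., Borodich, E., Gasnikov, A., Feoktistov, D. (2024). Lower bounds and optimal algorithms for non-smooth convex decentralized optimization over time-varying networks. arXiv:2405.18031.
- Kovalev, D., Gasanov, E., Gasnikov, A., Richtárik, P. (2021). Lower bounds and optimal algorithms for smooth and strongly convex decentralized optimization over time-varying networks. *NeurIPS*.
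- Lee, Y. T., Sidford, A. (2014). Path finding methods for linear programming. *FOCS*.
- Lee, Y. T., Yue, M.-C. (2021). Universal barrier is $n$-self-concordant. *Math. Oper. Res.* 46.
- Liu, S. C., Song, Z., Zhang, H., Zhang, L., Zhou, T. (2023). Space-efficient interior point method, with applications to linear programming and maximum weight bipartite matching. *ICALP*.
- Luo, R., Rodomanov, A., Stich, S. U. (2026). Efficient gradient methods for distributed saddle problems. arXiv:2605.18604.
- Nesterov, Y. (2004). *Introductory Lectures on Convex Optimization*. Kluwer.
- Nesterov, Y., Nemirovski, A. (1994). *Interior-Point Polynomial Algorithms in Convex Programming*. SIAM.
- Nisan, N., Wigderson, A. (1993). Rounds in communication complexity revisited. *SIAM J. Comput.* 22.
- Qiu, Y. (2012). On the UMD constants for a class of iterated $L_p(L_q)$ spaces. *J. Funct. Anal.* 263.
- Savitch, W. (1970). Relationships between nondeterministic and deterministic tape complexities. *J. Comput. Syst. Sci.* 4.
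- Scaman, K., Bach, F., Bubeck, S., Lee, Y. T., Massoulié, L. (2018). Optimal algorithms for non-smooth distributed optimization in networks. *NeurIPS*.
- Tsitsiklis, J., Luo, Z.-Q. (1987). Communication complexity of convex optimization. *J. Complexity* 3.
- Vempala, S., Wang, R., Woodruff, D. (2020). The communication complexity of optimization. *SODA*.
- Yarmoshik, D., Klimenko, M. (2026). A communication complexity lower bound for nonuniformly convex consensus optimization. arXiv:2606.12675.

# Appendix

## A Proof of Theorem 1

### A.1 The Hard Instance

**Parameters.** Fix integers $\Delta\ge2$ and $L,J\ge1$, and a power of two $q$ with
$$q\ge(8\Delta)^{L+1}.\tag{2}$$
Put $k=q^L$, $K=Jk$, $N=2^\Delta$ and $\eta=\Delta/q^3$.

**States.** Let $\mathcal A$ be the set of the $N$ polynomials over $\mathbb F_2$ of degree less than $\Delta$. Put $\operatorname{par}(a)=1$ if the constant coefficient of $a$ is zero, and $\operatorname{par}(a)=-1$ otherwise.

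We evaluate states in $\mathbb F_{q^3}$ and identify the subfield $\mathbb F_q$ with $\{1,\dots,q\}$. Distinct states agree at fewer than $\Delta$ points. Let $u_a\in\mathbb R^{q^6}$ be the indicator vector of the graph $\{(\theta,a(\theta)):\theta\in\mathbb F_{q^3}\}$, scaled to unit norm. Define
$$\operatorname{eq}(a,b)=\langle u_a,u_b\rangle,\qquad \operatorname{ne}(a,b)=1-\operatorname{eq}(a,b).$$
Then $\operatorname{eq}(a,a)=1$, and $0\le\operatorname{eq}(a,b)\le\eta$ for $a\ne b$.

**Pointers.** The input consists of maps $\pi_1,\dots,\pi_K\colon\mathcal A\to\mathcal A$. Alice holds those with odd index, and Bob holds those with even index.

A *path* is a sequence of states $v=(v_0,\dots,v_K)$ with $v_0=0$. Let $P_A$ be the set of paths with $v_t=\pi_t(v_{t-1})$ for all odd $t$. Define $P_B$ in the same way for even $t$. The only path in $P_A\cap P_B$ is the *true path* $w^*$.

**Blocks.** A *block of height $h\in\{0,\dots,L\}$* is a set $I=\{iq^h+1,\dots,(i+1)q^h\}\subseteq\{1,\dots,k\}$. The block of height $L$ is the *root*. If $h\ge1$, then $I$ splits into $q$ children $I_j=\{t_{j-1}+1,\dots,t_j\}$, where $t_j=iq^h+jq^{h-1}$.

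For a sequence of states $v=(v_0,\dots,v_k)$, define labels $\lambda_I(v)\in\mathbb F_q^{L-h}$ from the top down. The root has the empty label, and
$$\lambda_{I_j}(v)=\big(\lambda_I(v),\ v_{t_0}(j)\big).$$
Write $\lambda_t$ for the label of the block $\{t\}$. For two such sequences $v$ and $w$, put
$$T_t(v,w)=[\lambda_t(v)=\lambda_t(w)]\,\big(\operatorname{eq}(v_{t-1},w_{t-1})-\eta\big)\,\operatorname{ne}(v_t,w_t).$$
Directly from the definition,
$$T_t(v,w)\le0\quad\text{unless}\quad v_{t-1}=w_{t-1}\ \text{ and }\ v_t\ne w_t.\tag{3}$$

### A.2 Auxiliary Lemmas

The following lemmas are proved in Appendix B.

**Lemma 1.** If $v,w\in\mathcal A^{k+1}$ are distinct and $v_0=w_0$, then $\sum_{t=1}^kT_t(v,w)\ge1/2$.

**Lemma 2.** Let $\delta=\frac12(100k)^{2-2J}$. For some $d_0<k^2q^{13}$, one can assign to each path $v$ two vectors $s(v),x(v)\in\mathbb R^{d_0}$ of norm at most $4\sqrt k$, independently of the pointers, so that:

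1. $\langle s(v),x(v)\rangle=0$ for every path $v$;
2. $\langle s(v),x(w)\rangle\ge\delta$ for distinct $v,w\in P_A$;
3. $\langle s(v),x(w)\rangle\le-\delta$ for distinct $v,w\in P_B$.

In a *phase* of a two-party protocol, Alice and Bob simultaneously send one message each.

**Lemma 3.** Let the pointers be independent and uniformly random. Consider a protocol with at most $K-1$ phases and at most $B'$ bits in total, where $N\ge100K^2B'$. Any guess of $\operatorname{par}(w^*_K)$ based on its transcript is correct with probability at most $0.6$.

**Lemma 4.** Let $H=\max\{1,\lfloor\chi/3\rfloor\}$. There is a network satisfying Assumptions 3 and 4, with disjoint node sets $V_1,V_2$ of equal size at least $n/3$, that has the following property.

Suppose that Alice knows the functions on $V_1$, Bob knows those on $V_2$, and all others are zero. Then they can simulate any $B$-bit protocol using one phase of at most $2H^2B$ bits for every $H$ rounds. After each phase, the state of every node is known to at least one of them.

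The same holds for a fixed network with $H=\max\{1,\lfloor\sqrt\chi/3\rfloor\}$.

### A.3 Proof of Theorem 1

**Choice of parameters.** Put
$$\Delta=\big\lceil\log_2\big(200(d\ln\kappa)^3\chi^2B\big)\big\rceil,\qquad L_0=\big\lceil\sqrt{\ln d/\ln\Delta}\,\big\rceil,$$
and let $q$ be the least power of two with $q\ge(8\Delta)^{L_0+1}$.

Write $\ell=\ln(16d\chi B\ln\kappa)$. Then $\Delta=O(\ell)$, and the hypothesis $\sqrt d\ge\Lambda$ gives $\ln\ell\le\ln d$. Hence $\ln q=O(\sqrt{\ln d\ln\ell})$, and $\Lambda\ge q^{13}$ if $C$ is large enough.

Let $k=q^L$ be the largest power of $q$ with $q^{10}k\le\min\{\sqrt d,\kappa\}$. Then $L\ge1$. Since $q^{L_0}\ge\Delta^{L_0^2}\ge d$, we have $L\le L_0$, so (2) holds. Also $d_0+1\le d$, and we leave the extra coordinates unused.

Let $J$ be the largest integer with
$$10(100k)^{2J-1}\le\kappa.\tag{4}$$
Then $1\le J\le\ln\kappa$. By maximality, $J\ge\ln\kappa/(4\ln(100k))\ge(\ln\kappa)/q$. Therefore
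$$q^{-12}\min\{\sqrt d,\kappa\}\ln\kappa\ \le\ K\ \le\ d\ln\kappa.\tag{5}$$

**Objective functions.** For $(x,\tau)\in\mathbb R^{d_0}\times\mathbb R$, define
$$g_A(x,\tau)=\max_{v\in P_A}\Big(-\langle s(v),x\rangle+\tfrac\delta2|\tau-\operatorname{par}(v_K)|\Big),\qquad g_B(x,\tau)=\max_{v\in P_B}\langle s(v),x\rangle.$$
These functions are convex and $5\sqrt k$-Lipschitz. Alice knows $g_A$, and Bob knows $g_B$. Taking $v=w^*$ in both maxima gives
$$g_A(x,\tau)+g_B(x,\tau)\ge\tfrac\delta2|\tau-\operatorname{par}(w^*_K)|.\tag{6}$$
By Lemma 2, both functions vanish at $(x(w^*),\operatorname{par}(w^*_K))$. This point has norm at most $5\sqrt k$.

If $r>0$, put $R=\sqrt{\epsilon/r}$, so that $MR=\kappa\epsilon$ in both cases. Give the nodes of $V_1$ the function
$$z\mapsto\frac{MR}{25k}\,g_A\big(5\sqrt k\,z/R\big).$$
Give the nodes of $V_2$ the same rescaling of $g_B$, and give the remaining nodes zero. All these functions are $M$-Lipschitz. Their average $f$ is nonnegative and vanishes at a point of norm at most $R$.

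Thus Assumptions 1 and 2 hold, and $\min p\le\epsilon/2$. Every $\epsilon$-approximate solution $z$ therefore satisfies $f(z)\le3\epsilon/2$. If the $\tau$-coordinate of $z$ did not have the sign $\operatorname{par}(w_K^*)$, then (6) and (4) would give
$$f(z)\ge\frac13\cdot\frac{MR}{25k}\cdot\frac\delta2=\frac{\kappa\epsilon}{3(100k)^{2J-1}}\ge\frac{10\epsilon}3.$$
So every $\epsilon$-approximate solution reveals $\operatorname{par}(w_K^*)$.

**Decentralized communication.** Suppose that a protocol solves (1) in at most $(K-2)H$ rounds. Alice and Bob simulate it in $K-2$ phases by Lemma 4. In one more phase, they announce the sign of the $\tau$-coordinate of the output.

They use $B'\le2KH^2B$ bits and are correct with probability at least $2/3$. By (5) and the choice of $\Delta$, we have $N\ge100K^2B'$. This contradicts Lemma 3.

Hence more than $(K-2)H\ge K\chi/12$ rounds are needed, and more than $K\sqrt\chi/12$ on the fixed network. The theorem follows from (5) and $\Lambda\ge q^{13}$. ∎

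## B Proofs of Lemmas from Section A.2

### B.1 Proof of Lemma 1

Define a number $\Sigma_I$ for each block by
$$\Sigma_{\{t\}}=\big(\operatorname{eq}(v_{t-1},w_{t-1})-\eta\big)\operatorname{ne}(v_t,w_t),\qquad \Sigma_I=\sum_{j=1}^q[v_{t_0}(j)=w_{t_0}(j)]\,\Sigma_{I_j}.$$
Unrolling the recursion shows that $\Sigma_{\rm root}=\sum_tT_t(v,w)$. Put
$$\mu_h=1-2\eta-q\eta\sum_{i=0}^{h-1}\Delta^i.$$
By (2), we have $\mu_h\ge1-2\eta-2\Delta^L/q^2\ge1/2$ for $h\le L$.

Let $I=\{t_0+1,\dots,t_0+q^h\}$ be a block of height $h$. We prove two claims by induction on $h$:

- **(a)** $\Sigma_I\ge-\eta\Delta^h$.
- **(b)** If $v_{t_0}=w_{t_0}$, then $\Sigma_I=0$ when $v$ and $w$ agree on $I$, and $\Sigma_I\ge\mu_h$ otherwise.

For $h=0$, both claims follow from the bounds on $\operatorname{eq}$. Now let $h\ge1$.

Suppose that $v_{t_0}\ne w_{t_0}$. These two polynomials agree at fewer than $\Delta$ points, so fewer than $\Delta$ children contribute. Each contributes at least $-\eta\Delta^{h-1}$. This gives (a).

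Suppose that $v_{t_0}=w_{t_0}$, so that all children contribute. If $v$ and $w$ agree on $I$, each contributes zero. Otherwise, consider the child that contains the first disagreement in $I$. The sequences agree at its starting boundary, so it contributes at least $\mu_{h-1}$. Every other child contributes at least $-\eta\Delta^{h-1}$. Hence $\Sigma_I\ge\mu_h$. This gives (b), and therefore (a).

Applying (b) to the root proves the lemma. ∎

### B.2 Proof of Lemma 2

**One stage.** Let $e_\lambda$, for $\lambda\in\mathbb F_q^L$, be the standard basis of $\mathbb R^k$. For $v\in\mathcal A^{k+1}$, define
$$s'(v)=\bigoplus_{t=1}^k(-1)^t\,e_{\lambda_t(v)}\otimes(u_{v_{t-1}},1)\otimes(u_{v_t},1),$$
$$x'(v)=\bigoplus_{t=1}^k e_{\lambda_t(v)}\otimes(u_{v_{t-1}},-\eta)\otimes(-u_{v_t},1).$$
These vectors have dimension $k^2(q^6+1)^2$ and norm at most $2\sqrt k$. They satisfy
$$G(v,w):=\langle s'(v),x'(w)\rangle=\sum_{t=1}^k(-1)^tT_t(v,w),\qquad G(v,v)=0.$$

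Let $v\ne w$ and $v_0=w_0$. If both sequences follow the same pointers at the odd steps, then $T_t\le0$ at those steps by (3). Lemma 1 then gives $G(v,w)\ge\sum_tT_t\ge1/2$. If they follow the same pointers at the even steps, the same argument gives $G(v,w)\le-1/2$.

Both hypotheses are symmetric in $v$ and $w$. Hence the quantity
$$-\langle s'(v)-s'(w),\,x'(v)-x'(w)\rangle=G(v,w)+G(w,v)\tag{7}$$
is at least $1$ in the first case and at most $-1$ in the second.

**Several stages.** Split a path into stages $v^l=(v_{lk},\dots,v_{(l+1)k})$ for $0\le l<J$. Since $k$ is even, Alice owns the odd steps of every stage. Let $\rho=1/(100k)$, and put
$$S(v)=\sum_l\rho^ls'(v^l),\qquad X(v)=\sum_l\rho^lx'(v^l),\qquad \gamma(v)=\langle S(v),X(v)\rangle.$$
We have $(1-\rho)^{-2}-1\le3\rho$ and $G(v^0,v^0)=0$. Therefore $|\gamma(v)|\le12k\rho<1$. Define
$$s(v)=\big(S(v),X(v),-\gamma(v),1\big),\qquad x(v)=\big(X(v),S(v),1,-\gamma(v)\big).$$
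Their dimension is $2k^2(q^6+1)^2+2<k^2q^{13}$. Their squared norms are at most $8k/(1-\rho)^2+2\le16k$. Moreover,
$$\langle s(v),x(w)\rangle=-\langle S(v)-S(w),\,X(v)-X(w)\rangle,\tag{8}$$
which proves property 1.

For $v\ne w$, let $l$ be the first stage with $v^l\ne w^l$. These two stages start at the same state, and all earlier stages cancel in (8). Hence (8) equals $\rho^{2l}$ times the quantity (7) for the pair $(v^l,w^l)$, up to an error of at most
$$\rho^{2l}\cdot16k\big((1-\rho)^{-2}-1\big)\le48k\rho\cdot\rho^{2l}<\rho^{2l}/2.$$
Since $\rho^{2l}/2\ge\delta$, properties 2 and 3 follow. ∎

### B.3 Proof of Lemma 3

This is the argument of Nisan and Wigderson (1993), adapted to simultaneous messages. By averaging, we may assume that the protocol is deterministic.

Let $\mathcal H_j$ consist of the messages of the first $j$ phases together with $w_1^*,\dots,w_j^*$. Fixing $\mathcal H_j$ imposes separate conditions on the two inputs, so they remain independent. Let $\beta_j$ be the expected total variation distance between the law of $w^*_{j+1}$ given $\mathcal H_j$ and the uniform law. Then $\beta_0=0$.

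Fix $1\le j<K$. By symmetry, suppose that Alice owns $\pi_j$. Let $\mathcal G$ consist of $\mathcal H_{j-1}$ and Bob's message in phase $j$. For $a\in\mathcal A$, let $d_a(\mathcal G)\in[0,1]$ be the distance between the law of $\pi_{j+1}(a)$ given $\mathcal G$ and the uniform law.

The values $\pi_{j+1}(a)$ are independent of each other and of $w_1^*,\dots,w^*_{j-1}$. The mutual information therefore satisfies
$$\sum_aI(\pi_{j+1}(a);\mathcal G)\le I(\pi_{j+1};\mathcal G)\le B'.$$
The inequalities of Pinsker and Jensen give $\frac1N\sum_a\mathbb E\,d_a(\mathcal G)\le\sqrt{B'/N}$.

Given $\mathcal G$, the inputs are still independent, and Alice's input has the same law as it has given $\mathcal H_{j-1}$. The rest of $\mathcal H_j$, including $w_j^*$, is a function of her input. It therefore carries no further information about $\pi_{j+1}$. Consequently,
$$\beta_j=\mathbb E\,d_{w_j^*}(\mathcal G)\le\beta_{j-1}+\frac1N\sum_a\mathbb E\,d_a(\mathcal G)\le\beta_{j-1}+\sqrt{B'/N}.$$
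Thus $\beta_{K-1}\le0.1$. Exactly half of the states have each parity, so the guess is correct with probability at most $0.6$. ∎

### B.4 Proof of Lemma 4

If the floor in the definition of $H$ is zero, take two nodes joined by a link, with $W=I-\frac12\mathbf 1\mathbf 1^\top$. Each round is then one phase. Otherwise, let $n=3H$ and split the nodes into sets $V_1,V_2,V_3$ of size $H$.

**Time-varying network.** In the $j$-th round of each phase, the network is a star centered at the $j$-th node of $V_3$. Let $W_t$ be its Laplacian divided by $n$. The eigenvalues on $\mathbf 1^\perp$ lie in $[1/n,1]$ and $n\le\chi$, so Assumptions 3 and 4 hold.

Before its turn, a center hears only from the earlier centers of the phase. By induction, all messages sent by centers are determined by the states of $V_3$ at the start of the phase.

**Fixed network.** Take a path graph on which $V_3$ lies between $V_1$ and $V_2$. Let $W$ be its Laplacian divided by $4$. The eigenvalues on $\mathbf 1^\perp$ are $\sin^2(\pi j/2n)\in[n^{-2},1]$, and $n^2\le\chi$. Information needs more than $H$ rounds to travel between $V_1$ and $V_2$.

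**Simulation.** Suppose that, at the start of a phase, Alice knows the states of $V_1\cup V_3$ and Bob knows those of $V_2\cup V_3$. In both networks, Alice can then simulate $V_1$ throughout the phase, and Bob can simulate $V_2$. They exchange the messages that these nodes sent to $V_3$, at most $H^2B$ bits each. Both can now update the states of $V_3$. ∎

## C Proof of Theorem 2

We use the notation of Section A.1 with $J=1$, and write $w$ for the true path.

### C.1 The Hard Linear Program

**Variables.** Let $\hat u_a=(1,q^{3/2}u_a)\in\{0,1\}^{q^6+1}$. A *table* is a vector $Y$ of $(q^6+1)^3$ variables. It represents the function
$$Y(a,c)=\langle Y,\ \hat u_a\otimes\hat u_a\otimes\hat u_c\rangle,\qquad a,c\in\mathcal A.$$

For each block $\{t\}$ and each $\lambda\in\mathbb F_q^L$, introduce a table $Y_{\{t\},\lambda}$. For each block $I$ of height $h\ge1$ and each $\lambda\in\mathbb F_q^{L-h}$, introduce tables $Z_{I,\lambda,0},\dots,Z_{I,\lambda,q}$. We write $Y_{I,\lambda}$ for the last of them. There are at most $2k^2$ tables, and hence at most $k^2q^{19}$ variables.

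**Constraints.** For all admissible indices and all $a,b,c\in\mathcal A$, impose
$$\begin{aligned}
Z_{I,\lambda,0}(a,a)&\le0, &&\text{(L1)}\\
Z_{I,\lambda,j}(a,c)&\le Z_{I,\lambda,j-1}(a,b)+Y_{I_j,(\lambda,a(j))}(b,c), &&\text{(L2)}\\
Y_{\{t\},\lambda}(a,\pi_t(a))&\le0, &&\text{(L3)}\\
Y_{\rm root}(0,c)&\ge1\quad\text{if }\operatorname{par}(c)=-1. &&\text{(L4)}
\end{aligned}$$
There are at most $4k^2N^3$ constraints. In the form $Ax\le b$, their coefficients lie in $\{0,\pm1\}$ and their right-hand sides lie in $\{0,-1\}$. Only (L3) depends on the pointers.

**Lemma 5.** If $\operatorname{par}(w_k)=-1$, every point violates some constraint by at least $1/(5k)$. If $\operatorname{par}(w_k)=1$, there is a feasible point with all entries in $[-6,6]$.

### C.2 Proof of Lemma 5

**The case $\operatorname{par}(w_k)=-1$.** In every block $I$, use the label $\lambda_I(w)$. Add the following constraints:

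- (L1) with $a=w_{t_0}$;
- (L2) with $(a,b,c)=(w_{t_0},w_{t_{j-1}},w_{t_j})$ for each $j$;
- (L3) with $a=w_{t-1}$;
- (L4) with $c=w_k$.

All variables cancel, leaving $0\le-1$. At most $5k$ constraints were added, which proves the claim.

**The case $\operatorname{par}(w_k)=1$.** Set every table with $\lambda\ne\lambda_I(w)$ to zero. The constraints indexed by such a label involve only zero tables, so they hold. From now on, we consider the true labels and omit them from the notation. Put
$$\xi_h=q\eta(6\Delta)^h,\qquad \omega_h=1-2\eta-3q\sum_{i=0}^{h-1}\xi_i.$$
By (2), for $h\le L$ we have $\xi_h\le1$ and $\omega_h\ge1-2\eta-(6\Delta)^L/q\ge1/2$.

We construct tables satisfying (L1)–(L3) by induction on the height. For a block $I=\{t'+1,\dots,t''\}$ of height $h$, we maintain
$$\begin{aligned}
Y_I(a,c)&\ge-\xi_h &&\text{for all }a,c,\\
Y_I(w_{t'},c)&\ge\omega_h\,[c\ne w_{t''}] &&\text{for all }c.
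\end{aligned}\tag{9}$$

For $h=0$, take $Y_{\{t\}}(a,c)=(\operatorname{eq}(a,w_{t-1})-\eta)\operatorname{ne}(c,w_t)$. This satisfies (9). It also satisfies (L3), because it is positive only if $a=w_{t-1}$ and $c\ne w_t$.

For $h\ge1$, let
$$\sigma_j=\omega_{h-1}-j(\xi_{h-1}+\eta)\in[0,1],\qquad m_j(a)=\sum_{i=1}^j[a(i)=w_{t_0}(i)],$$
and define
$$Z_j(a,c)=\sigma_j\operatorname{eq}(a,w_{t_0})\operatorname{ne}(c,w_{t_j})-2\operatorname{ne}(a,w_{t_0})\big((j+1)\eta+\xi_{h-1}m_j(a)\big).$$
Apart from the scalars $\sigma_j$ and $2$, each factor is a linear function of $\hat u_a$ or $\hat u_c$ with coefficients in $[-1,1]$. So $Z_j$ is represented by a table with entries in $[-3,3]$. The same is true of the leaf tables.

*Suppose that $a=w_{t_0}$.* Then $Z_j(a,c)=\sigma_j\operatorname{ne}(c,w_{t_j})$, so (L1) holds. The child table in (L2) has the true label. There are two possibilities for $b$.

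- If $b=w_{t_{j-1}}$, then $Z_{j-1}(a,b)=0$. Constraint (L2) follows from the second line of (9), since $\sigma_j\le\omega_{h-1}$.
- If $b\ne w_{t_{j-1}}$, the right side of (L2) is at least $\sigma_{j-1}(1-\eta)-\xi_{h-1}\ge\sigma_j\ge Z_j(a,c)$.

Finally, $Z_q(a,c)\ge0$ for all $c$, and $Z_q(a,c)\ge(1-\eta)\sigma_q\ge\omega_h$ for $c\ne w_{t_q}$. This gives (9) for this $a$.

*Suppose that $a\ne w_{t_0}$.* The first term of $Z_j$ lies in $[0,\eta]$, and $1\le2\operatorname{ne}(a,w_{t_0})\le2$. This gives (L1), and also
$$Z_j(a,c)-Z_{j-1}(a,b)\le-\xi_{h-1}\,[a(j)=w_{t_0}(j)].$$
If $a(j)\ne w_{t_0}(j)$, the child table in (L2) is zero. Otherwise, its values are at least $-\xi_{h-1}$. In both cases (L2) holds. Since $m_q(a)<\Delta$,
$$Z_q(a,c)\ge-2(q+1)\eta-2\Delta\xi_{h-1}\ge-\xi_h.$$

This completes the induction. At the root, (9) gives $Y_{\rm root}(0,c)\ge1/2$ for every $c\ne w_k$, and in particular whenever $\operatorname{par}(c)=-1$. Doubling all variables gives (L4) and preserves the homogeneous constraints (L1)–(L3). ∎

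### C.3 Proof of Theorem 2

Let $\Delta=\lceil\log_2(100d^3S)\rceil$, and choose $L_0$ and $q$ as in Section A.3. Let $k=q^L$ be the largest power of $q$ with $q^{10}k\le\sqrt d$. As before, $\Lambda(d,S)\ge q^{13}$, $L\ge1$, and (2) holds.

The program has at most $d$ variables, which we pad to $d$, and $(dS)^{O(1)}$ constraints. Since $1/(5k)\ge d^{-1/2}$, Lemma 5 shows that it satisfies the promise of the theorem. The answer determines $\operatorname{par}(w_k)$.

Place the constraints (L3) with even $t$ at the end of the stream. Bob can generate this part, and Alice can generate the rest. By passing the memory contents back and forth, they simulate $P$ passes and announce the answer in $2P$ phases, using at most $2PS$ bits.

If $2P\le k-1$, this contradicts Lemma 3, because $N\ge100k^3S$. Hence
$$P\ge k/2\ge\sqrt d/q^{12}\ge\sqrt d/\Lambda(d,S).\qquad∎$$

## D Proofs of Theorem 3 and Corollary 1

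### D.1 Proof of Theorem 3

**Flooding.** Let $D=\lceil2\chi\ln n\rceil$. By Assumptions 3 and 4, a product of $D$ consecutive matrices $I-W_t$ differs from $\frac1n\mathbf 1\mathbf 1^\top$ by at most $(1-1/\chi)^{D/2}<1/n$ in operator norm. All its entries are therefore positive. So a record that every recipient forwards in every round reaches all nodes within $D$ rounds.

**Facts about barriers.** Write $\|\cdot\|_z$ for the norm defined by $\nabla^2\Phi(z)$, and $\|\cdot\|_z^*$ for its dual. Put $\psi(y,z)=\|y+\nabla\Phi(z)\|_z^*$. We use the following properties of a $\nu$-self-concordant barrier (Nesterov, 2004, Sections 4.1–4.2).

1. $\|\nabla\Phi(z)\|_z^*\le\sqrt\nu$.
2. If $\theta=\|z'-z\|_z<1$, then $z'$ lies in the domain. The local norms at $z$ and $z'$ differ by a factor of at most $1/(1-\theta)$, and $\|\nabla\Phi(z')-\nabla\Phi(z)\|_z^*\le\theta/(1-\theta)$.
3. If $z+v$ and $z-v$ both lie in the domain, then $\|v\|_z\le3\nu$.
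4. If $\psi<1$, an exact Newton step reduces it to at most $(\psi/(1-\psi))^2$.
5. If $\tau>0$ and $\psi(\tau c,z)\le1/10$, then $\langle c,z\rangle$ is within $2\nu/\tau$ of its infimum.

**Messages.** Let $H_i$ be the last Hessian decoded from node $i$, initially the identity. Node $i$ sends the entries of $H_i^{-1/2}\nabla\phi_i$ and $H_i^{-1/2}\nabla^2\phi_i\,H_i^{-1/2}$, rounded to precision $\nu^{-O(1)}$.

The eigenvalues of this matrix lie in $[\nu^{-O(1)},\nu^{O(1)}]$. At the first iterate this follows from facts 2 and 3, because the body has diameter at most $5$ and contains the ball of radius $1/2$ around $(0,2)$. At later iterates it follows from fact 2, because each step has local norm at most $1/5$, as shown below. By fact 1, the transmitted vector has norm $\nu^{O(1)}$.

Hence $O(d^2\ln\nu)$ bits per node ensure that
$$\|\tilde g-\nabla\Phi\|_z^*\le0.01,\qquad 0.99\,\nabla^2\Phi\preceq\tilde H\preceq1.01\,\nabla^2\Phi.$$
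A message carries at most $n$ such records.

**Convergence.** We show that $\psi(y,z)\le1/10$ after every step. This holds initially.

Multiplying $y$ by $1\pm\alpha$ increases $\psi$ by at most $\alpha(\sqrt\nu+0.1)\le0.055$. The domain has diameter at most $5\sqrt n$, so fact 2 gives $\|\cdot\|_z^*\le5\sqrt n\,\|\cdot\|$. The change of $y$ in line 3 therefore increases $\psi$ by at most $0.05$. Thus $\psi\le1/6$ before every step.

An exact Newton step would give $\psi\le1/25$. The computed step differs from it by at most $0.012$ in the local norm, so its own local norm is at most $1/5$. By fact 2, $\psi\le1/10$ after the computed step.

Initially $\|y\|\le\nu^{O(1)}$, so the algorithm takes $O(\sqrt\nu\ln(\nu\kappa))$ steps of $D$ rounds each. By fact 5, the final error is at most $1/(2\kappa^2)$. ∎

### D.2 Proof of Corollary 1

The lower bound is Theorem 1 with $\chi=1$. Theorem 3 gives $O(\sqrt d\ln(d\kappa))$ rounds. It remains to attain $O(\kappa)$ rounds when $\kappa\le\sqrt d\ln\kappa$, in which case $\ln\kappa=O(\ln d)$.

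As suggested by Arjevani and Shamir (2015), replace each $f_i$ by its Moreau envelope with parameter $\epsilon/M^2$. This changes the objective by at most $\epsilon/2$. The new gradients have norm at most $M$ and are $(M^2/\epsilon)$-Lipschitz.

Run the accelerated gradient method on the ball of radius $R$, with gradients rounded to Euclidean error $\zeta$. After $T$ rounds, its error is $O\big(M^2R^2/(\epsilon T^2)+\zeta R\big)$ (d'Aspremont, 2008). Taking $\zeta$ to be a small multiple of $\epsilon/R$ gives $T=O(\kappa)$, with messages of $O(d\ln(d\kappa))\le B$ bits. ∎
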